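# The singular set of a collapsed Ricci limit space has codimension at least one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheeger and Colding hoped that the singular set of a possibly collapsed Ricci limit space has codimension at least one with respect to a natural measure. We prove this for every renormalized limit measure, and more generally for every RCD(K,N) space. In fact, outside a set of codimension at least $1+\varepsilon(N)$, the metric tangent cone is unique and is either $\mathbb R^k$ or a half-space, where $k$ is the essential dimension. The half-space points form a $(k-1)$-rectifiable boundary. We deduce a sharp exponential bound for the number of non-Euclidean scales on manifolds with a lower Ricci bound and no lower volume bound.

## 1. Introduction

Let $(X,d,m)$ be an RCD(K,N) space with $1<N<\infty$, of full support and not a point. The main examples are Gromov–Hausdorff limits of $n$-manifolds with a uniform lower Ricci bound, equipped with a renormalized limit measure. There is an integer $k=\dim X$, the *essential dimension*, such that
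$$\mathcal R=\{x:\text{every tangent cone at }x\text{ is isometric to }\mathbb R^k\}$$
has full measure [CC1, CN, MN, BS]. The singular set is $\mathcal S=X\setminus\mathcal R$.

Cheeger and Colding [CC1, p. 408] hoped that the regular set is connected, that all regular points have the same dimension, and that the singular set has codimension at least one with respect to a natural measure. Colding and Naber [CN] proved the first statement, and Ren [R] recently proved the second. For Hausdorff measure the third is false: Pan and Wei [PW] constructed limits with $k=2$ and $\dim_{\mathcal H}\mathcal S>2$. We prove it for $m$.

Codimension with respect to $m$ is measured, as in [CC2], by
$$m_{-\beta}(E)=\lim_{\rho\to0}\ \inf\Big\{\sum_l\frac{m(B_{r_l}(x_l))}{r_l^{\beta}}:\ E\subset\bigcup_lB_{r_l}(x_l),\ r_l\le\rho\Big\}.$$
If $m(B_r)$ is comparable to $r^k$, then $m_{-\beta}$ is comparable to $\mathcal H^{k-\beta}$.

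**Previous results.** In the noncollapsed case, $\mathcal S$ is a rectifiable boundary together with a set of codimension at least two [CC1, DG, BNS]; see [CJN] for finer structure. That theory rests on tangent cones being metric cones, which fails under collapse. A collapsed limit need not contain any open set that is a manifold [HNW, Z], although spaces with $k=2$ are topological surfaces [BD].

For general collapsed spaces it was known that $m(\mathcal S)=0$ and that perimeter measures do not charge $\mathcal S$ [BPS2]. The latter gives no bound on codimension: a Cantor set in $\mathbb R^k$, $k\ge2$, can have dimension close to $k$ and be null for every perimeter measure. To our knowledge, $m_{-\beta}(\mathcal S)=0$ was not known for any $\beta>0$.

**New results.** Let $\partial X$ be the set of points at which every tangent cone is isometric, as a pointed metric space, to $(\mathbb R^k_+,0)$, where $\mathbb R^k_+=\mathbb R^{k-1}\times[0,\infty)$.

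**Theorem A.** *There is $\varepsilon=\varepsilon(N)>0$ such that the following hold for every RCD(K,N) space $X$ of essential dimension $k\ge1$.*

1. *$m_{-1-\varepsilon}\big(X\setminus(\mathcal R\cup\partial X)\big)=0$.*
2. *Up to $m_{-1-\varepsilon}$-null sets, $\mathcal R$ and $\partial X$ are countable unions of sets bi-Lipschitz to subsets of $\mathbb R^k$ and $\mathbb R^{k-1}$, respectively.*
3. *The measure $m_{-1}$ is $\sigma$-finite on $\mathcal S$. In particular, $m_{-\beta}(\mathcal S)=0$ for every $\beta<1$.*

Part 3 is sharp, since $\mathbb R^k_+$ with Lebesgue measure is a Ricci limit space. Part 1 says that boundary is the only codimension-one singularity. Our $\varepsilon$ comes from a compactness argument. We do not know whether every $\varepsilon<1$ works, as it does in the noncollapsed case.

The second theorem is uniform, and so has content for smooth manifolds. Put $X_{x,r}=(X,d/r,m/m(B_r(x)),x)$, and fix a metric $\mathsf D$ for pointed measured Gromov–Hausdorff convergence. Call $r$ an *$\eta$-bad scale* at $x$ if $\mathsf D(X_{x,r},\mathbb R^j)>\eta$ for every integer $0\le j\le N$. Let $n_\eta(x)$ be the number of $\eta$-bad scales among $1,\frac12,\frac14,\dots$

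**Theorem B.** *For $\eta>0$ and $0<\beta<1$, every RCD(−(N−1),N) space $X$ and every $o\in X$ satisfy*
$$\frac1{m(B_1(o))}\int_{B_1(o)}2^{\beta n_\eta}\,dm\le C(N,\eta,\beta).$$

Thus on any complete $n$-manifold with $\mathrm{Ric}\ge-(n-1)$, however collapsed, the points with at least $L$ bad scales occupy a fraction at most $C2^{-\beta L}$ of each unit ball. For small $\eta$ the estimate fails at $\beta=1$ on the half-line, and hence on thin capped cylinders.

**Outline.** We stratify $X$ by the number of lines that *every* tangent cone splits off, as in [CC1, MN], and test the strata with Frostman measures. Blowing up reduces the problem to points where some tangent cone contains no line (§4, §8).

A codimension-one measure $\nu$ on such points is detected by the Laplacian of every distance function (§5). At a typical point these Laplacians blow up to multiples of one measure. This forces all distance functions to have the same blow-up, and then forces the space to be one-dimensional (§6). A stopping-time argument turns this rigidity into a gain in the exponent (§7).

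We also need $m(B_r(x))\le Cr^k$ at every point. We derive this in §3 from Ren's corrected entropy inequality, which is our only use of [R].

## 2. Conventions and tools

By scaling we assume $-(N-1)\le K\le0$. Constants $C,c>0$ depend only on $N$ unless stated otherwise. Balls are open, $\operatorname{avg}_B$ is the mean with respect to $m$, and $d_p=d(p,\cdot)$. We write
$$v(x,r)=v(B_r(x))=\frac{m(B_r(x))}{r}.$$

Let $(\mathcal M,\mathsf D)$ be the compact space of pointed RCD(−(N−1),N) spaces with $m(B_1(o))=1$. It includes the point, which has dimension $0$. Spheres are $m$-null, so $X_{x,r}$ depends continuously on $X$, $x$ and $r$. The set of tangent cones at a point is closed and invariant under rescaling.

Let $\mathcal P_j\subset\mathcal M$ be the compact set of RCD(0,N) spaces of the form $\mathbb R^j\times Z$, where $Z$ may be a point. Put
$$\xi_j(x,r)=\mathsf D(X_{x,r},\mathcal P_j),\qquad \mathcal E_j(X)=\{x:\lim_{r\to0}\xi_j(x,r)=0\},\qquad F(X)=X\setminus\mathcal E_1(X).$$
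These sets are Borel, and $\mathcal E_0=X$. We use the following known facts.

**(T1) Basic analysis.** The Bishop–Gromov, Poincaré, Sobolev and weak Harnack inequalities hold uniformly on balls of bounded radius, and on all balls if $K=0$; see [BB] for the last two. For Lipschitz $f$, $|\nabla f|$ equals the pointwise Lipschitz constant almost everywhere [Ch]. An RCD(0,N) space containing a line splits as a metric measure space [G1].

**(T2) Dimension.** Essential dimension is lower semicontinuous on $\mathcal M$ [K]. A space of dimension one is a line, half-line, interval or circle, and its measure has locally bounded density [KL]. In particular, Theorem A holds for $k=1$.

**(T3) Splitting maps** [J, G3, BPS1, ABS]. For a harmonic map $u:B\to\mathbb R^j$ let $G_u=(\langle\nabla u_a,\nabla u_b\rangle)_{a,b}$. Call $u$ *$\delta$-splitting on $B$* if $\operatorname{avg}_B|G_u-I|\le\delta$.

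- (a) For $r\le4$, a harmonic function on $B_{2r}$ satisfies $\sup_{B_r}|\nabla u|^2\le C\operatorname{avg}_{B_{2r}}|\nabla u|^2$. It also satisfies Bochner's inequality $\frac12\Delta|\nabla u|^2\ge|\operatorname{Hess}u|^2+K|\nabla u|^2$ weakly. Consequently, if $u$ is $\delta$-splitting on $B_{4r}$ with $\delta,r\le1$, then $|\nabla G_u|\le C|\operatorname{Hess}u|$ on $B_{2r}$ and
$$r^2\operatorname{avg}_{B_{2r}}|\operatorname{Hess}u|^2\le C(\delta+|K|r^2).$$
- (b) If $r$ and $\xi_j(x,r)$ are small in terms of $\delta$ and $N$, there is a $\delta$-splitting map $B_{4r}(x)\to\mathbb R^j$.
- (c) Let RCD($K_i$,N) spaces $(X_i,x_i)$ converge to $Y$, with $K_i\to0$. Suppose $u_i(x_i)=0$ and, for each $R$, the map $u_i$ is $o(1)$-splitting on $B_R(x_i)$. Then $Y=\mathbb R^j\times Z$, and $u_i$ subconverges locally uniformly to the projection onto $\mathbb R^j$.

**(T4) Measure Laplacians.** If $K=0$, then $\Delta d_p$ is a Radon measure away from $p$, and $\Delta d_p\le(N-1)d_p^{-1}m$ [G2]. If equi-Lipschitz functions $b_i$ on converging spaces tend locally uniformly to $b$, and the measures $|\Delta b_i|$ are locally uniformly bounded, then $\Delta b_i\to\Delta b$ weakly [AH].

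**(T5) Second derivatives along geodesics** [GT]. Let $f\in D(\Delta)$. Let $\mu_t$ be a Wasserstein geodesic between compactly supported measures of bounded density, with velocity $V_t$. Then $t\mapsto\int f\,d\mu_t$ is $C^2$, with second derivative $\int\operatorname{Hess}f(V_t,V_t)\,d\mu_t$.

**(T6) Frostman's lemma.** If $E$ is Borel and $m_{-\beta}(E)>0$, there is a nonzero measure $\mu$ with compact support in $E$ such that $\mu(B_r(x))\le r^{-\beta}m(B_r(x))$ for all $x$ and $r\le1$. This is Frostman's lemma on a weighted tree [BP, §3.1 and Appendix B], applied to dyadic cubes [HK], with weight $r^{-\beta}m(Q)$ for a cube $Q$ of size $r$.

We choose blow-up scales by the following observation.

**Lemma 2.1.** *Let $h(B_s(y))=m(B_s(y))^as^b$, with $0\le a\le1$ and $b\in\mathbb R$. Let $\nu\ne0$ be a compactly supported measure such that $\nu/h$ is bounded on balls of radius at most $r_0\le1$. Then there are $x\in\operatorname{supp}\nu$ and $r\le r_0$ such that*
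$$\frac{\nu(\overline B)}{h(B)}\le C\,\frac{\nu(B_r(x))}{h(B_r(x))}\qquad\text{for every ball $B$ of radius at most $r$.}$$

*Proof.* Among balls centered in $\operatorname{supp}\nu$ of radius at most $r_0$, choose one on which $\nu/h$ is at least half its supremum. For any $B$, the set $\overline B\cap\operatorname{supp}\nu$ is covered by $C$ balls of the same radius centered in that set. Their values of $h$ are comparable to $h(B)$. ∎

## 3. A volume bound at every point

**Proposition 3.1.** *Let $k=\dim X\ge1$ and let $Q\subset X$ be bounded. There is $C_Q<\infty$ such that $m(B_r(x))\le C_Qr^k$ for all $x\in Q$ and $r\le1$.*

*Proof.* For $k=1$ use (T2). Otherwise we may increase $N$ so that $2\le k<N$. Constants in this proof may depend on $X$ and on the region considered.

We first state Ren's result. Define, almost everywhere,
$$\Phi(y)=-\log\lim_{r\to0}\frac{m(B_r(y))}{\omega_kr^k}.$$
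Fix a ball $U=B_R(z)$ and a Lipschitz cutoff $0\le\chi\le1$ that equals $1$ on $B_{2R}(z)$ and vanishes outside $B_{3R}(z)$. Put $\Psi=\chi\Phi$. With $P_t$ the heat semigroup and $p_t^y$ its kernel, let
$$\mathcal F_y(t)=t\int|\nabla\log p_t^y|^2p_t^y\,dm-\int p_t^y\log p_t^y\,dm-\frac k2\log t+2P_t\Psi(y).$$
By [R, Theorem 1.2, Lemma 3.1 and Proposition 3.3], $\Phi\in L^2_{\rm loc}$, and there are $C,t_0>0$ such that
$$\mathcal F_y(t)\le\mathcal F_y(a)+C\qquad(y\in U,\ 0<a<t<t_0).$$

Put $\Theta(y,r)=\log(m(B_r(y))/r^k)$. The Gaussian bounds [JLZ] give $\mathcal F_y(r^2)=\Theta(y,r)+2P_{r^2}\Psi(y)+O(1)$. Let $a\to0$ along a sequence for which $P_a\Psi\to\Psi$ almost everywhere. We obtain
$$\Theta(y,r)+2P_{r^2}\Psi(y)\le\Phi(y)+C\qquad\text{for a.e. }y\in U\text{ and all }r^2<t_0.\tag{3.1}$$
For fixed $r$ the left side is bounded on $U$. Since $U$ is arbitrary, $\Phi$ is locally bounded below. After multiplying $m$ by a constant, we may therefore assume $\Psi\ge0$.

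Let $x\in B_{R/2}(z)$, let $r$ be small, and put $w=e^{-\alpha d_x/r}$. The Gaussian bounds give $\int d_y\,p^y_{r^2}\,dm\le Cr$. By Jensen's inequality, a small fixed $\alpha>0$ therefore gives $P_{r^2}w\ge w/2$. Hence
$$2\int_UwP_{r^2}\Psi\,dm\ \ge\ \int_Uw\Phi\,dm-2e^{-\alpha R/(2r)}\|\Psi\|_{L^1}.$$
Since $\int_Uw\,dm\ge c\,m(B_r(x))\ge cr^N$, the error is at most $C\int_Uw\,dm$. Integrating (3.1) against $w$ now gives
$$\int_Uw\,\Theta(\cdot,r)\,dm\le C\int_Uw\,dm.$$
Bishop–Gromov gives $\Theta(y,r)\ge\Theta(x,r)-C(1+d(x,y)/r)$ and $\int_Uw(1+d_x/r)\,dm\le Cm(B_r(x))$. Thus $\Theta(x,r)\le C$. ∎

## 4. Propagation of splitting

Let $\mathcal G_j(X)$ be the set of points $x$ near which there is a harmonic map $u$ into $\mathbb R^j$ with $\operatorname{avg}_{B_s(x)}|G_u-I|\to0$ as $s\to0$. By (T3c), $\mathcal G_j\subset\mathcal E_j$. We put $\mathcal G_0=X$. The next lemma is a weighted maximal function argument of the kind used in [BPS1, BNS].

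**Lemma 4.1.** *There is $\lambda_0(N)>0$ with the following property. Let $u:B_{4r}(x)\to\mathbb R^j$ be $\delta$-splitting, with $r\le1$ and $\delta':=\delta+|K|r^2\le\lambda\le\lambda_0$. Then there is a Borel set $A\subset B_r(x)\cap\mathcal G_j$ such that:*

- *$u$ is $C\sqrt\lambda$-splitting on $B_s(y)$ for all $y\in A$ and $s\le r/5$;*
- *$B_r(x)\setminus A$ is covered by balls $B_l$ centered in $B_r(x)$, of radii $r_l\le r$, with*
$$\sum_lv(B_l)(r/r_l)^{1/2}\le C\lambda^{-1}\delta'\,v(x,r).\tag{4.1}$$

*Proof.* Let $A$ be the set of $y\in B_r(x)$ such that
$$s^2\operatorname{avg}_{B_s(y)}|\operatorname{Hess}u|^2\le\lambda(s/r)^{1/2}\qquad\text{for all }s\le r/5.$$
Every other point of $B_r(x)$ is the center of a ball $B$ of radius $s\le r/5$ with
$$v(B)(r/s)^{1/2}<\lambda^{-1}r\int_B|\operatorname{Hess}u|^2\,dm.$$
The $5r$-covering lemma and (T3a) give (4.1).

For $y\in A$, the Poincaré inequality bounds the mean oscillation of $G_u$ on $B_s(y)$ by $C\sqrt\lambda(s/r)^{1/4}$. This is summable over dyadic scales, and $\operatorname{avg}_{B_{r/5}(y)}|G_u-I|\le C\delta$. The first assertion follows. Moreover, $y$ is a Lebesgue point of $G_u$, with value $G$ satisfying $|G-I|\le C\sqrt\lambda$. If $\lambda_0$ is small, the map $G^{-1/2}u$ shows that $y\in\mathcal G_j$. ∎

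**Lemma 4.2.** *Let $X_i\to Y$ in $\mathcal M$. Let $\nu_i$ be measures on $X_i$, supported within a fixed distance of the base points and converging weakly to $\nu$. Assume that*
$$\nu_i(B_s(y))\le\Lambda s^{-1/4}v(y,s)\qquad(y\in X_i,\ s\le1)$$
*and that $\nu(\mathcal E_j(Y))>0$. Then for each $\eta>0$ there are $\kappa,\rho>0$ and, for all large $i$, Borel sets $A_i\subset\mathcal G_j(X_i)$ such that $\nu_i(A_i)\ge\kappa$ and $\xi_j(y,s)\le\eta$ for $y\in A_i$ and $s\le\rho$.*

*Proof.* For $j=0$ take $A_i=X_i$, since $\xi_0(y,s)\to0$ uniformly as $s\to0$. Let $j\ge1$.

By Egorov's theorem there is a compact $Q\subset Y$ with $\nu(Q)>0$ on which $\xi_j(\cdot,r)\to0$ uniformly. Multiplying $\nu_i$ by cutoffs that shrink slowly to $Q$, we may replace $\nu$ by $\nu|_Q$.

Apply Lemma 2.1 to $\nu$ with $h(B_s)=s^{-1/2}v(B_s)$ and a small $r_0$. This gives a ball $B=B_r(x)$ with $x\in Q$. Put $M=\nu(B)/h(B)>0$. Choose $x_i\to x$ and let $B^i=B_r(x_i)$. For large $i$,
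$$\nu_i(B^i)\ge\tfrac12Mh(B^i),\qquad \nu_i(B')\le CMh(B')\quad\text{for all balls $B'$ of radius at most $r$}.$$
Indeed, for radii $s$ with $\Lambda s^{1/4}\le M$, the second inequality follows from the hypothesis. The remaining radii lie in a compact subinterval of $(0,r]$, where it follows from weak convergence and Lemma 2.1.

Fix $\lambda\le\lambda_0$ small in terms of $\eta$. Then choose $\delta$ and $r_0$ so small that $\delta'\ll\lambda$ and, for large $i$, (T3b) provides a $\delta$-splitting map on $B_{4r}(x_i)$. Let $A_i$ be given by Lemma 4.1. Then
$$\nu_i(B^i\setminus A_i)\le CM\lambda^{-1}\delta'h(B^i)\le\tfrac14Mh(B^i).$$
So $\nu_i(A_i)\ge Mh(B)/8$ for large $i$. Finally, (T3c) and compactness give $\xi_j(y,s)\le\eta$ on $A_i$ whenever $\lambda$ and $s/r$ are small in terms of $\eta$. ∎

We record two consequences.

**(C1)** Under the convergence and growth assumptions of Lemma 4.2, if $\nu_i(\mathcal E_j(X_i))=0$ for all $i$, then $\nu(\mathcal E_j(Y))=0$.

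**(C2)** Every Borel subset of $\mathcal E_j\setminus\mathcal G_j$ is $m_{-5/4}$-null. To see this, apply (T6) and then Lemma 4.2 to a constant sequence.

## 5. A lower density bound on the non-splitting set

In §§5–7, $Z$ is an RCD(0,N) space that is not a point, and $F=F(Z)$. The linear dependence on $\delta$ in the next lemma is essential.

**Lemma 5.1.** *Let $r\le1$ and $d(x,p)\ge100r$, and put $\delta=|\Delta d_p|(B_{8r}(x))/v(x,r)$. There is a $C\delta$-splitting function on $B_{4r}(x)$. If $\delta\le\delta_0(N)$, then $F\cap B_r(x)$ is covered by balls $B_l$ centered in $B_r(x)$, of radii $r_l\le r$, with*
$$\sum_lv(B_l)(r/r_l)^{1/4}\le C\delta^{1/(4N)}\,|\Delta d_p|(B_{8r}(x)).\tag{5.1}$$

*Proof.* Normalize so that $r=1$ and $m(B_1(x))=1$. Let $u$ be harmonic on $B_8(x)$ with $w=d_p-u\in W^{1,2}_0(B_8(x))$. We use the truncation method of [BG]. Testing with the truncation of $w$ at height $t$ gives
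$$\int_{\{|w|\le t\}}|\nabla w|^2\,dm\le t\delta.$$
If $\delta=0$, then $w=0$. Otherwise the Sobolev inequality, applied to the truncation, gives $m(\{|w|\ge t\})\le C(\delta/t)^\gamma$ for some $\gamma=\gamma(N)>1$. Apply Cauchy–Schwarz on $\{|w|\le\delta\}$ and on each set $\{2^n\delta<|w|\le2^{n+1}\delta\}$:
$$\int|\nabla w|\,dm\le C\delta+C\sum_{n\ge0}(2^{n+1}\delta^2)^{1/2}2^{-n\gamma/2}\le C\delta.$$
Since $u$ minimizes energy, (T3a) gives $|\nabla u|\le C$ on $B_4(x)$. There $\big||\nabla u|^2-1\big|\le C|\nabla w|$, so $u$ is $C\delta$-splitting.

Lemma 4.1 with $\lambda=\lambda_0$ now covers $F\cap B_1(x)$ by balls with $\sum v(B_l)r_l^{-1/2}\le C\delta$. Each term is at least $cr_l^N$, so $r_l\le C\delta^{1/N}$. This gives (5.1). ∎

For $0\le\tau\le1/(4N)$ put
$$q_\tau(B_s(x))=q_\tau(x,s)=\Big(\frac{s^{1/2}}{v(x,s)}\Big)^{\tau}.$$
If balls $B'$ and $B$ of radii $r'\le r\le1$ intersect, Bishop–Gromov gives
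$$q_\tau(B')\le C(r/r')^{N\tau}q_\tau(B)\le C(r/r')^{1/4}q_\tau(B).\tag{5.2}$$

**Lemma 5.2.** *Suppose $\operatorname{diam}Z>20$ and $m(B_1(o))=1$. Let $\nu$ be a probability measure concentrated on $F\cap B_1(o)$, with $\nu\le\Lambda q_\tau v$ on balls of radius at most $1$. Then every $x$ outside a set of $\nu$-measure at most $1/2$ satisfies*
$$\nu(B_r(x))\ge c(N,\Lambda)\,v(x,r)\qquad\text{whenever }r\le1\text{ and }q_\tau(x,r)\le3.$$

*Proof.* Choose $p$ with $d(o,p)=10$, and let $\sigma$ be the restriction of $|\Delta d_p|$ to $B_5(o)$. Laplacian comparison and integration against a cutoff give $\sigma(Z)\le C_0(N)$. Put $D(x,s)=\sigma(B_s(x))/v(x,s)$, and fix a small $\delta>0$.

Let $E$ be the set of $x\in F\cap B_1(o)$ for which some $r\le1$ satisfies $q_\tau(x,r)\le3$ and $D(x,r/5)\le\delta$. For such $x$ and $r$ put $s_n=40^{-n}r/5$. There is a first $n\ge0$ with
$$D(x,s_{n+1})>40^{-N}D(x,s_n).$$
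Otherwise $D(x,s_n)\to0$, and Lemma 5.1 gives $o(1)$-splitting functions on the balls $B_{s_n/2}(x)$. Since the radii form a geometric sequence, (T3c) would then give $x\in\mathcal E_1$.

Put $s=s_{n+1}$. The choice of $n$ gives
$$D(x,40s)\le40^{-Nn}\delta,\qquad\sigma(B_{40s}(x))\le C\sigma(B_s(x)).$$
Apply Lemma 5.1 at radius $5s=40^{-n-1}r$. By (5.2), each covering ball satisfies $\nu(B_l)\le C\Lambda40^{n/4}(5s/r_l)^{1/4}v(B_l)$. Hence
$$\nu(B_{5s}(x))\le C\Lambda40^{n/4}(40^{-Nn}\delta)^{1/(4N)}\sigma(B_{40s}(x))\le C\Lambda\delta^{1/(4N)}\sigma(B_s(x)).$$
By the $5r$-covering lemma, $E$ has outer $\nu$-measure at most $C\Lambda\delta^{1/(4N)}$. Choose $\delta=\delta(N,\Lambda)$ so that this is at most $1/4$.

By the same covering lemma, the points with $\sigma(B_{r/5}(x))>4C_0\nu(B_r(x))$ for some $r\le1$ have outer $\nu$-measure at most $1/4$. At each remaining point of $F\cap B_1(o)$, the condition $q_\tau(x,r)\le3$ implies
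$$4C_0\nu(B_r(x))\ge\sigma(B_{r/5}(x))>\delta v(x,r/5)\ge c\delta v(x,r).\qquad∎$$

## 6. Rigidity in codimension one

Call $(Z,\nu)$ a *critical pair* if $\nu\neq0$ is a Radon measure concentrated on $F(Z)$ and, for some $\Lambda$, $\nu\le\Lambda v$ on balls of radius at most $1$. The model is the half-line with Lebesgue measure, with $\nu$ the point mass at its endpoint.

**Proposition 6.1.** *If $(Z,\nu)$ is a critical pair, then $\dim Z=1$.*

*Proof.* Call $x$ *thick* if $\liminf_{r\to0}\nu(B_r(x))/v(x,r)>0$. Steps 1 and 2 apply to every critical pair.

**Step 1: $\nu$-almost every point is thick. A tangent cone at a thick point contains no line and carries no nonconstant Lipschitz harmonic function.**

If the non-thick points had positive measure, we could restrict $\nu$ to those in a small ball, rescale and normalize. This would contradict Lemma 5.2 with $\tau=0$.

Suppose a tangent cone at $x$ contains a line. Then there are $\delta_i$-splitting functions on $B_{4r_i}(x)$ with $\delta_i,r_i\to0$. Lemma 4.1 with $\lambda=\lambda_0$ gives $\nu(B_{r_i}(x))\le C\Lambda\delta_iv(x,r_i)$, so $x$ is not thick.

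For the last assertion we argue as in [CCM]. Let $w$ be harmonic on a tangent cone $Y$ at $x$, with $\operatorname{ess\,sup}|\nabla w|=1$. Then $1-|\nabla w|^2$ is a bounded nonnegative supersolution with essential infimum $0$. By the weak Harnack inequality, its mean on $B_R$ tends to $0$ as $R\to\infty$. By (T3c), the blow-downs of $Y$ contain lines. They are also tangent cones at $x$, so $x$ is not thick.

**Step 2: distance functions have the same blow-ups almost everywhere.**

Call a $1$-Lipschitz function $b$ *admissible* in either of two cases:

- $b=-d_p$, where $\nu(\{p\})=0$;
- $\Delta b$ is a nonnegative Radon measure, and every point starts a ray along which $b$ increases at unit speed.

At thick points, $\limsup_{r\to0}\nu(B_{5r}(x))/\nu(B_r(x))<\infty$. So the differentiation theorem for measures holds with respect to $\nu$ [F, 2.8.17 and §2.9]. Thus, for admissible $b$ and $\nu$-a.e. $x$, there is a number $c_b(x)$ with
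$$|\Delta b-c_b(x)\nu|(B_r(x))=o(v(x,r)).\tag{6.1}$$
We have $c_b(x)\ge0$ almost everywhere. Indeed, $\nu\perp m$ because $m(F)=0$, while the negative part of $\Delta b$ is absolutely continuous with respect to $m$.

A *blow-up* at $x$ is a limit $(Y,\nu_\infty,b_\infty)$ of
$$\Big(Z_{x,r_i},\ \frac{\nu}{v(x,r_i)},\ \frac{b-b(x)}{r_i}\Big),\qquad r_i\to0.$$
Every sequence of scales has a subsequence along which this limit exists. By (6.1) and (T4),
$$\Delta b_\infty=c_b(x)\nu_\infty.$$
Every point of $Y$ starts a ray along which $b_\infty$ increases at unit speed. In particular $|\nabla b_\infty|=1$ almost everywhere, and Step 1 forces $c_b(x)>0$.

Let $b'$ be another admissible function, blown up along the same scales. Then $b_\infty/c_b(x)-b'_\infty/c_{b'}(x)$ is Lipschitz and harmonic, and vanishes at the base point. By Step 1 it is zero. Comparing gradients gives $c_b(x)=c_{b'}(x)$, so $b_\infty=b_\infty'$. As this holds for all blow-ups, for $\nu$-a.e. $x$ we have
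$$(b-b')(y)-(b-b')(x)=o(d(x,y))\qquad(y\to x).\tag{6.2}$$

**Step 3: the blow-up of a distance function is affine along geodesics.**

Fix an admissible $b=-d_p$. Almost every $x$ satisfies (6.1) and is a $\nu$-density point of one of the sets
$$T_n=\{x':\nu(B_r(x'))\ge v(x',r)/n\text{ for all }r\le1/n\},$$
with $x\in T_n$. Let $(Y,\nu_\infty,b_\infty)$ be any blow-up at such a point. Applying (C1) to cutoffs of the rescaled measures shows that $(Y,\nu_\infty)$ is a critical pair. The function $b_\infty$ is admissible for it.

The support of $\nu_\infty$ contains the base point. Each of its points is a limit of points of $T_n$, and is therefore thick for $\nu_\infty$. By Step 1, the open set $\Omega=Y\setminus\operatorname{supp}\nu_\infty$ contains the interior of every geodesic. In particular it is dense. On $\Omega$ the function $b_\infty$ is harmonic with $|\nabla b_\infty|=1$, so Bochner's inequality gives $\operatorname{Hess}b_\infty=0$ there.

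We claim that any two points of $Y$ are joined by a geodesic along which $b_\infty$ is affine. Take two small closed balls in $\Omega$. The union of all geodesics joining them is a compact subset of $\Omega$. Multiplying $b_\infty$ by a Lipschitz cutoff with bounded Laplacian gives a function in $D(\Delta)$ that agrees with $b_\infty$ near this set.

Let $\pi$ be the optimal geodesic plan between the normalized restrictions of $m$ to the two balls. Apply (T5) to every normalized restriction of $\pi$. It follows that $b_\infty$ is affine along $\pi$-almost every geodesic. The claim follows by letting the two balls tend to the given points.

**Step 4: $\nu_\infty$ is a point mass.**

Apply (6.2) in $(Y,\nu_\infty)$ to $b_\infty$ and $-d_z$, where $z$ ranges over a countable dense set of non-atoms. For $\nu_\infty$-a.e. $y$ and every such $z$, the function $b_\infty+d_z$ has zero slope at $y$. It is affine along some geodesic from $y$ to $z$, and hence constant along it. Therefore
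$$b_\infty(z)=b_\infty(y)+d(y,z).$$
By density this holds for all $z\in Y$. So $y$ is the unique minimum point of $b_\infty$. Thus $\nu_\infty$ is a point mass, necessarily at the base point.

**Step 5: conclusion.**

Step 4 holds for every blow-up at $\nu$-a.e. $x$. Hence $\nu(B_{4r}(x))/\nu(B_r(x))\to1$ almost everywhere, and $\nu$ is concentrated on the union of the sets
$$U_n=\{x:\nu(B_{4r}(x))<\tfrac32\nu(B_r(x))\text{ for all }r\le1/n\}.$$
Two distinct points of $U_n$ cannot be at distance $2r\le2/n$. Their $r$-balls would be disjoint, and both would lie in the $4r$-ball about whichever point has the smaller $r$-ball mass.

So each $U_n$ is countable, and $\nu$ has an atom $x$. Then $m(B_r(x))\ge\Lambda^{-1}\nu(\{x\})\,r$ for $r\le1$. Proposition 3.1 gives $\dim Z=1$. ∎

## 7. Improving the exponent

A direct compactness argument does not improve Proposition 6.1, because the limit could be the model half-line. We choose the point and the scale so as to exclude this.

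**Proposition 7.1.** *There is $\tau=\tau(N)\in(0,1/(4N)]$ with the following property. Let $\nu$ be a compactly supported measure concentrated on $F(Z)$. If, for some $\Lambda$ and all sufficiently small balls,*
$$\nu(B_s(x))\le\Lambda\,v(x,s)^{1-\tau}s^{\tau/2}=\Lambda\, q_\tau(x,s)v(x,s),$$
*then $\nu=0$.*

*Proof.* Otherwise there are counterexamples $(Z_i,\nu_i)$ with $\tau_i\to0$. Apply Lemma 2.1 with $h=q_{\tau_i}v$ and small $r_0$. Restrict to the selected ball, rescale and normalize. The hypotheses of Lemma 5.2 then hold with $\Lambda=\Lambda(N)$.

Let $x_i$ be a point of the unit ball satisfying the conclusion of that lemma. Write $v_i(r)=v(x_i,r)$ and $q_i(r)=q_{\tau_i}(x_i,r)$. Then $c\le v_i(1)\le C$ and $q_i(1)\to1$.

Let $\rho_i$ be the smallest number in $[\exp(-\tau_i^{-2}),1]$ such that $q_i\le3$ on $[\rho_i,1]$. On this interval,
$$c\,v_i(r)\le\nu_i(B_r(x_i))\le\Lambda q_i(r)v_i(r).\tag{7.1}$$
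In particular $q_i\ge c$ there. There are two cases.

- If $q_i(\rho_i)=3$, then $v_i(\rho_i)=3^{-1/\tau_i}\rho_i^{1/2}$. Since $v_i(r)\ge cr^{N-1}$, this forces $\rho_i\to0$.
- Otherwise $\rho_i=\exp(-\tau_i^{-2})$, and $v_i(\rho_i)\le C^{1/\tau_i}\rho_i^{1/2}$.

In both cases $\rho_i\to0$, and $v_i(\rho_i)\le\rho_i^{1/4}$ for large $i$.

Let $r_i$ maximize $r^{-1/8}v_i(r)$ on $[\rho_i,1]$. The maximum is at least $c$, whereas the value at $\rho_i$ tends to $0$. By Bishop–Gromov, $r_i/\rho_i\to\infty$.

Pass to a limit $(Y,y,\nu)$ of the spaces $(Z_i)_{x_i,r_i}$ with the measures $\nu_i|_{B_{r_i}(x_i)}/v_i(r_i)$. The space $Y$ is not a point. By (5.2) and $q_i(r_i)\le3$, the rescaled measures are bounded by $Cs^{-N\tau_i}v$ on balls of radius $s\le1$. Hence $\nu\le Cv$ on such balls, and (C1) shows that $\nu$ is concentrated on $F(Y)$. By (7.1) and the choice of $r_i$,
$$\nu(\overline B_s(y))\ge c\,v(y,s),\qquad v(y,s)\le s^{1/8}\qquad(0<s<1).$$
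Thus $(Y,\nu)$ is a critical pair, and $y$ lies in $\operatorname{supp}\nu$ but is not an atom.

On the other hand, $\dim Y=1$ by Proposition 6.1. By (T2), $F(Y)$ has at most two points, so every point of $\operatorname{supp}\nu$ is an atom. This is a contradiction. ∎

## 8. Proof of Theorem A

Assume $k\ge2$. Take $\tau$ from Proposition 7.1 and put $\varepsilon=\tau/2$. Constants may now depend on $X$ and on a bounded region.

**Step 1: blow-ups cannot be Euclidean of lower dimension.** *Let $j<k$, and let $Q\subset X$ be a compact set on which $\xi_j(\cdot,r)\to0$ uniformly. If $x_i\in Q$, $r_i\to0$ and $X_{x_i,r_i}\to\mathbb R^j\times Z$, then $Z$ is not a point.*

Suppose that $Z$ is a point. Let $t_i$ be the least $t\in[r_i,1]$ with
$$m(B_{2t}(x_i))=2^{j+1/2}m(B_t(x_i)),$$
or $t_i=1$ if there is none. The doubling ratio of $\mathbb R^j$ is $2^j$, so $t_i/r_i\to\infty$. Iterating the doubling bound below $t_i$ gives
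$$m(B_s(x_i))\ge c(s/t_i)^{j+1/2}m(B_{t_i}(x_i))\qquad(r_i\le s\le t_i).$$
Taking $s=r_i$ and using Proposition 3.1 shows that $t_i\to0$.

A subsequence of $X_{x_i,t_i}$ therefore converges to some $\mathbb R^j\times Z'$. Its doubling ratio at radius $1$ is $2^{j+1/2}$, so $Z'$ is not a point, and the limit has dimension at least $j+1$. Yet its balls at the base point satisfy $m(B_s)\ge cs^{j+1/2}$ for all $s\le1$. This contradicts Proposition 3.1.

**Step 2: $m_{-1-\varepsilon}(X\setminus\mathcal E_{k-1})=0$.**

Otherwise $m_{-1-\varepsilon}(\mathcal E_j\setminus\mathcal E_{j+1})>0$ for some $0\le j\le k-2$. By (T6) and Egorov's theorem, there is a measure $\mu\ne0$ with $\mu(B_s)\le s^{-\tau/2}v(B_s)$, supported on a compact set $Q\subset\mathcal E_j\setminus\mathcal E_{j+1}$ on which $\xi_j(\cdot,r)\to0$ uniformly. Proposition 3.1 gives $v(B_s)\le Cs^{j+1}$ near $Q$. Hence
$$\mu(B_s)\le Ch(B_s),\qquad h(B_s):=v(B_s)^{1-\tau}s^{(j+1/2)\tau}.$$

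Apply Lemma 2.1 with this $h$ and with $r_0\to0$. Restrict $\mu$ to the selected balls, rescale, and normalize to probability measures. On balls of radius $s\le1$ in the rescaled spaces, these measures are bounded by $Ch$. By Bishop–Gromov they are therefore also bounded by $Cs^{-1/4}v$.

A subsequence converges to a probability measure $\nu\le Ch$ on the closed unit ball of a space $Y=\mathbb R^j\times Z$. By Step 1, $Z$ is not a point. By (C1), $\nu(\mathcal E_{j+1}(Y))=0$. Since $\mathbb R^j\times\mathcal E_1(Z)\subset\mathcal E_{j+1}(Y)$, the projection $\nu_Z$ of $\nu$ to $Z$ is concentrated on $F(Z)$.

For $s\le1/2$, the part of $\operatorname{supp}\nu$ above $B_s(z)$ is covered by $Cs^{-j}$ balls of radius $2s$ centered on $\mathbb R^j\times\{z\}$. Each of them has $v\le Cs^jv_Z(z,s)$. Thus
$$\nu_Z(B_s(z))\le Cs^{-j}\big(s^jv_Z(z,s)\big)^{1-\tau}s^{(j+1/2)\tau}=Cv_Z(z,s)^{1-\tau}s^{\tau/2}.$$
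This contradicts Proposition 7.1.

**Step 3: $\mathcal E_{k-1}=\mathcal R\cup\partial X$.**

The inclusion $\supset$ follows from the splitting theorem. For the converse we use a persistence argument similar to one in [BD], where $k=2$ and the point is interior to a geodesic.

Let $x\in\mathcal E_{k-1}$. Each tangent cone at $x$ has the form $\mathbb R^{k-1}\times Z$. By Step 1 and (T2), $\dim Z=1$. Also $Z$ is noncompact, since otherwise blowing down would give the tangent cone $\mathbb R^{k-1}$.

As a pointed metric space, each tangent cone is therefore some $H_a$ with $a\in[0,\infty]$. Here $H_a$ is $\mathbb R^k_+$ based at distance $a$ from its boundary, and $H_\infty=\mathbb R^k$. If only $a=0$ occurs, then $x\in\partial X$. Otherwise, blowing up further shows that $H_\infty$ occurs.

In that case choose a closed neighborhood $\mathcal V$ of $\{H_a:a\ge2\}$, in the pointed Gromov–Hausdorff topology, that is disjoint from $\{H_a:a\le1\}$. For all small $r$,
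$$X_{x,r}\in\mathcal V\ \Longrightarrow\ X_{x,r/2}\in\mathcal V.$$
Indeed, a limit of the former spaces as $r\to0$ is $H_a$ with $a>1$, and then $H_{2a}$ is interior to $\mathcal V$.

Hence $X_{x,2^{-n}r_0}\in\mathcal V$ for some $r_0$ and all $n$. Every tangent cone is a dilation, by a factor in $[1,2]$, of a limit along these scales. So every tangent cone has $a>1$. Invariance under rescaling now forces $a=\infty$ for all of them, that is, $x\in\mathcal R$.

Steps 2 and 3 prove part 1.

**Step 4: rectifiability.**

Let $(T,j,H)$ be either $(\partial X,k-1,H_0)$ or $(\mathcal R,k,H_\infty)$. For each ball in a countable base of $X$, choose a countable $W^{1,2}$-dense subset of the harmonic $W^{1,2}$ maps from that ball to $\mathbb R^j$. Let $\mathcal U$ be the union of these families.

Fix a small $\delta>0$. For $u\in\mathcal U$ and $n\ge1$, let $A_{u,n}$ be the Borel set of $x\in T$ such that, for every $r\le1/n$:

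- $u$ is defined and $\delta$-splitting on $B_r(x)$;
- $(X,d/r,x)$ is within pointed Gromov–Hausdorff distance $\delta$ of $H$.

By the gradient estimate in (T3a), these sets cover $T\cap\mathcal G_j$. By (C2), the part of $T$ that they do not cover is $m_{-5/4}$-null, and hence $m_{-1-\varepsilon}$-null.

We claim that if $\delta$ is small enough, then
$$\tfrac12d(x,x')\le|u(x)-u(x')|\le2d(x,x')\qquad\text{for }x,x'\in A_{u,n}\text{ with }d(x,x')\le\delta/n.$$
Otherwise take counterexamples with $\delta\to0$ and rescale by $d(x,x')$. The limit space, based at either limit point, is $H$. When $H=H_0$, both points therefore lie on the boundary. By (T3c), the rescaled maps converge to the projection onto an $\mathbb R^j$ factor. This projection is isometric on the boundary of $H_0$, and on all of $H_\infty$. So $|u(x)-u(x')|/d(x,x')\to1$, a contradiction. This proves part 2.

Finally, Proposition 3.1 gives $m_{-1}\le C\mathcal H^{k-1}$ on bounded sets. So $m_{-1}$ is finite on each bounded bi-Lipschitz piece of $\partial X$. The rest of $\mathcal S$ is $m_{-1}$-null by parts 1 and 2. This proves part 3. ∎

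## 9. Proof of Theorem B

Fix $\eta$ and $\beta$, and write $n=n_\eta$. For $(X,o)\in\mathcal M$ put
$$f_L(X)=\int_{B_1(o)}2^{\beta\min(n,L)}\,dm,\qquad M_L=\sup_{\mathcal M}f_L.$$
By monotone convergence it suffices to bound $M_L$ independently of $L$. Suppose that $M_L\to\infty$.

Call $Y$ a *concentration limit* if there are $X_i\to Y$ and $L_i\to\infty$ with $\liminf f_{L_i}(X_i)/M_{L_i}>0$. Such limits exist by compactness. Choose one whose dimension $j$ is maximal, and put
$$\nu_i=M_{L_i}^{-1}\,2^{\beta\min(n,L_i)}\,m|_{B_1(o_i)}.$$
A subsequence converges to a measure $\nu\ne0$ on $Y$.

For dyadic $r$, let $n^r$ count the bad dyadic scales that are at most $r$. This is the function $n$ of the space rescaled by $r$, and $n\le\log_2(1/r)+n^r$. The definition of $M_{L_i}$ therefore gives
$$\nu_i(B_r(x))\le Cr^{-\beta}m(B_r(x))\qquad(r\le1).$$
The same bound holds for $\nu$. By Theorem A, $\nu$ is concentrated on $\mathcal E_j(Y)$; this is trivial if $j=0$.

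Every member of $\mathcal P_j$ other than $\mathbb R^j$ has dimension greater than $j$. By (T2) and compactness, there is $\eta'>0$ such that every member of the compact set
$$\mathcal K=\{W\in\mathcal M:\mathsf D(W,\mathcal P_j)\le\eta',\ \mathsf D(W,\mathbb R^j)\ge\eta\}$$
has dimension greater than $j$. Apply Lemma 4.2 with $\eta'$. We obtain sets $A_i\subset B_1(o_i)$ and numbers $\kappa,\rho>0$, and we may take $\rho$ dyadic.

The points with $n^\rho=0$ have $\nu_i$-measure at most $\rho^{-\beta}/M_{L_i}$, which tends to $0$. Remove them from $A_i$. For each remaining $x$, let $r(x)$ be its largest bad dyadic scale not exceeding $\rho$. Then $(X_i)_{x,r(x)}\in\mathcal K$.

Select balls $B_l=B_{r_l}(x_l)$, with $r_l=r(x_l)$, greedily in order of decreasing radius, always choosing a center that is not yet covered. The balls of half these radii are disjoint, so $\sum_lm(B_l)\le C$. Every $x\in A_i$ lies in some $B_l$ with $r_l\ge r(x)$, and then $n(x)\le\log_2(1/\rho)+n^{r_l}(x)$. Hence, for large $i$,
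$$\frac\kappa2\le\nu_i(A_i)\le\rho^{-\beta}\sum_lm(B_l)\,\frac{f_{L_i}\big((X_i)_{x_l,r_l}\big)}{M_{L_i}}.$$
So there are $W_i\in\mathcal K$ with $f_{L_i}(W_i)/M_{L_i}\ge c\kappa\rho^\beta$. A subsequential limit of $W_i$ is a concentration limit of dimension greater than $j$. This contradicts the choice of $Y$. ∎
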